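\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Regularity of stationary $p$-harmonic maps\\ into arbitrary compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
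\maketitle

\begin{abstract}
We prove the $\epsilon$-regularity theorem for stationary $p$-harmonic maps from a domain of $\R^m$ into any closed Riemannian manifold, for every $1<p\le m$. For $p\neq2$ this was known for homogeneous targets. It follows that such a map is $C^{1,\alpha}$ outside a closed $\cH^{m-p}$-null set, and everywhere if $p=m$.

When $p$ is not an integer, we show that the singular set is rectifiable and that its $r$-neighborhood has volume at most $Cr^{\lfloor p\rfloor+1}$. This removes both the homogeneity assumption and the loss in the exponent from a theorem of Naber, Valtorta and Veronelli.

The proof uses no gauge and no compensated compactness. It relies only on the stress-energy tensor and on the inequality $|\Delta_pu|\le A|\nabla u|^p$.
\end{abstract}

\tableofcontents

\section{Introduction}
This article concerns stationary critical points of the energy $\int|\nabla u|^p$ among maps with values in a compact manifold $N$ without boundary. The basic question is whether such a map is regular on a ball where its normalized energy is small. We answer it affirmatively for every $p$ and every $N$, and we deduce optimal estimates on the singular set
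\[
\cS(u)=\{x:\ u\text{ is not continuous at }x\}.
\]

\subsection{Definitions and Notation}
Let $N\subset\R^n$ be a smooth closed submanifold and let $\Omega\subset\R^m$ be open. We assume $1<p\le m$, since for $p>m$ continuity is automatic. Throughout,
\[
k=m-p,\qquad p'=\frac p{p-1},\qquad \ba(\xi)=|\xi|^{p-2}\xi,\qquad B_r=B_r(0).
\]
To $u\in W^{1,p}(\Omega,\R^n)$ we associate
\[
e=|\nabla u|^p,\qquad \mu=e\,dx,\qquad P_{ij}=p|\nabla u|^{p-2}\partial_iu\cdot\partial_ju,\qquad T=T_u=eI-P .
\]
Thus $P\ge0$ and $\tr P=pe$. We write $\tr_VP$ for the trace of $P$ on the directions of a plane $V$. The normalized energy is $\theta(x,r)=r^{-k}\mu(B_r(x))$.

A map $u\in W^{1,p}(\Omega,N)$ is \emph{stationary $p$-harmonic} if it is critical for variations in the target and in the domain. The first condition is the weak equation $\operatorname{div}\ba(\nabla u)=-|\nabla u|^{p-2}II(u)(\nabla u,\nabla u)$. With $A=A(N)$, it implies
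\begin{equation}\label{E}\tag{E}
\Big|\int\ba(\nabla u)\cdot\nabla\zeta\Big|\le A\int|\zeta|\,d\mu
\end{equation}
for all compactly supported $\zeta\in W^{1,p}\cap L^\infty$. The second condition says that
\begin{equation}\label{S}\tag{S}
\int T:\nabla X=0
\end{equation}
for all compactly supported Lipschitz vector fields $X$.

Following \cite{NVV}, and with $\alpha$ as in Theorem \ref{th_eps} below, we set
\[
\|u\|_{x,r}=r\sup_{B_r(x)}|\nabla u|+r^{1+\alpha}[\nabla u]_{C^{0,\alpha}(B_r(x))},\qquad
\cB_r(u)=\{x\in B_1:\ \|u\|_{x,r}>1\}.
\]
The norm is infinite if $u\notin C^{1,\alpha}(B_r(x))$, so $\cS(u)\cap B_1\subset\cB_r(u)$.

\subsection{Background}
Minimizers are well understood. Hardt and Lin \cite{HL} showed that $\dim\cS(u)\le m-\lfloor p\rfloor-1$. Naber, Valtorta and Veronelli \cite{NVV} proved that $\Vol(B_r(\cB_r(u)))\le C_\eta r^{\lfloor p\rfloor+1-\eta}$ for all $\eta>0$. The loss $\eta$ was removed by Naber and Valtorta \cite{NV1} for $p=2$, and by Vedovato \cite{Ve} for all $p$.

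For stationary maps with $p=2$, regularity in dimension two goes back to Gr\"uter \cite{Gr} and Schoen \cite{Sch}. In higher dimensions the $\epsilon$-regularity theorem is due to Evans \cite{Ev} for spheres and to Bethuel \cite{Be} in general; see also \cite{RS}. For $p\ne2$, Toro and Wang \cite{TW} proved it when $N$ is a homogeneous space with a left invariant metric. For these targets and non-integer $p$, the estimate with exponent $\lfloor p\rfloor+1-\eta$ was extended to stationary maps in \cite{NVV}, by means of Lin's defect measure \cite{Lin}.

For general targets and $p\ne2$, partial regularity has remained a conjecture; see the account in \cite{DL}. The results of \cite{RSt,MPS,MS} need additional differentiability or integrability of $u$. Moreover, an example of Schlagenhauf \cite{Sc} shows that the antisymmetric structure which is decisive for $p=2$ does not by itself give continuity when $p=m>2$.

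\subsection{Main Results}
\subsubsection{Results for all exponents}
\begin{theorem}[$\epsilon$-regularity]\label{th_eps}
Let $1<p\le m$ and let $N$ be any closed manifold. There are $\epsilon_0,\alpha,C>0$, depending only on $m,p,N$, such that every stationary $p$-harmonic map $u:B_{2r}(x)\to N$ with $\theta(x,2r)\le\epsilon_0$ satisfies
\[
\|u\|_{x,r}\le C\theta(x,2r)^{1/p}\le1 .
\]
The same holds for every $u\in W^{1,p}(B_{2r}(x),\R^n)$ satisfying \eqref{E} and \eqref{S}, with constants depending on $m,n,p,A$.
\end{theorem}

\begin{corollary}\label{cor_partial}
Let $u:B_2\to N$ be stationary $p$-harmonic with $\int_{B_2}|\nabla u|^p\le\Lambda$. Then $\cS(u)$ is relatively closed, $u$ is locally $C^{1,\alpha}$ outside $\cS(u)$, and
\[
\cH^{m-p}(\cS(u))=0,\qquad \Vol\big(B_r(\cB_r(u))\big)\le C(m,p,N)\,\Lambda r^p\quad\text{for }0<r\le\tfrac12 .
\]
In particular, stationary $m$-harmonic maps have no singular points.
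\end{corollary}

For integer $p$ the exponent $p$ is optimal, as one sees by concentrating conformal maps $\R^p\to S^p$. For $p=2$, Jiang, Li and Yu \cite{JLY} have constructed singular sets of dimension exactly $m-2$.

\subsubsection{Improved estimates on the singular set}
As in \cite{NVV}, more is true if $p$ is not an integer, or if for some integer $b$ with $\lfloor p\rfloor\le b\le m-2$
\begin{equation}\label{B}\tag{B}
\text{all continuous stationary $p$-harmonic maps }S^i\to N,\ \ \lfloor p\rfloor\le i\le b,\ \text{ are constant.}
\end{equation}

\begin{theorem}\label{th_mink}
Let $N$ be any closed manifold and let $u:B_2\to N$ be stationary $p$-harmonic with $\int_{B_2}|\nabla u|^p\le\Lambda$. If $p$ is not an integer, then for $0<r\le\frac12$
\[
\Vol\big(B_r(\cS(u)\cap B_1)\big)\le\Vol\big(B_r(\cB_r(u))\big)\le C(m,p,N,\Lambda)\,r^{\lfloor p\rfloor+1}.
\]
In particular $\nabla u$ is bounded in weak $L^{\lfloor p\rfloor+1}(B_1)$. Moreover $\cS(u)$ is $(m-\lfloor p\rfloor-1)$-rectifiable.

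For any $p$, under assumption \eqref{B}, the same statements hold with $b+2$ in place of $\lfloor p\rfloor+1$.
\end{theorem}

The map $(y,z)\mapsto z/|z|$ with $z\in\R^{\lfloor p\rfloor+1}$ shows that the exponent $\lfloor p\rfloor+1$ cannot be increased.

\begin{remark}
We treat flat domains only, which is also the setting of the proofs for stationary maps in \cite{NVV}. Stationarity is used throughout. We do not address the continuity of weakly $m$-harmonic maps.
\end{remark}

\subsection{Sketch of the proof}
We measure by a number $w(x,r)$ how far $\mu$ is, in $B_r(x)$, from being supported on a $k$-plane. In Section \ref{sec_flat} we deduce from \eqref{S} that $w\theta^\sigma$ is summable over all locations and scales, for every small $\sigma>0$. This is a variant of the $L^2$ best approximation theorem of \cite{NV1} which needs no lower bound on the density.

In Section \ref{sec_approx} we prove the main estimate: if the flatness of a ball is at most $\delta$, then $u$ is within $\delta^{(1+\kappa)/p}$ of an $\R^n$-valued $p$-harmonic function. The natural size of the error is $\delta^{1/p}$, and the gain $\kappa>0$ is what matters. The hard case is that of integer $p$, when the energy may concentrate along a plane and $u$ may behave like a logarithm around it. We exclude this with a Pohozaev inequality. The use of such an inequality around an almost harmonic core is inspired by the energy identity of Naber and Valtorta \cite{NV2}; see \cite{DWW} for recent related estimates. Those works concern $p=2$, where $\epsilon$-regularity is available. Here energy may also concentrate away from the core, and we must show that such concentrations have the right sign.

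In Section \ref{sec_reg} we consider, for $\mu$-a.e.\ point, the last scale at which the oscillation of $u$ fails to decay almost linearly. The gain $\kappa$ and the summability of $w$ show that the points having such a scale carry a negligible part of the energy. This gives decay of $\theta$. Theorem \ref{th_mink} then follows by the covering method of \cite{NV1}.

\subsection{Preliminary properties}
Replacing $u$ by $Au$, we may take $A=1$. By a \emph{solution} we mean a map in $W^{1,p}(\Omega,\R^n)$ satisfying \eqref{S} and \eqref{E} with $A=1$. This class is invariant under rigid motions and dilations of the domain, and under adding constants. Unless stated otherwise, positive constants $c,C$ depend only on $m,n,p$ and on parameters already fixed.

It is well known that \eqref{S} makes $\theta(x,\cdot)$ nondecreasing. We also use
\[
\vartheta(y,r)=r^{-k}\int\Big(1-\frac{|x-y|^2}{r^2}\Big)_+d\mu(x)\le\theta(y,r).
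\]
Taking $X=(1-|x-y|^2/r^2)_+(x-y)$ in \eqref{S} gives
\begin{equation}\label{mono}
\partial_r\vartheta(y,r)=2r^{-k-3}\int_{B_r(y)}P(x-y,x-y)\,dx\ge0 .
\end{equation}

A \emph{$p$-harmonic function} is a weak $\R^n$-valued solution of $\operatorname{div}\ba(\nabla v)=0$. There is $\alpha_0\in(0,1)$ such that every $p$-harmonic function on $B_1$ satisfies
\begin{equation}\label{uhl}
\|\nabla v\|_{C^{0,\alpha_0}(B_{1/2})}\le C\inf_{a\in\R^n}\|v-a\|_{L^1(B_1)} .
\end{equation}
With $\|\nabla v\|_{L^p}$ on the right, this is the regularity theorem of \cite{Uh,AF}. The form above follows by the Caccioppoli inequality and the usual interpolation argument.

Fix $q=p-1+1/p$, so that $\max\{1,p-1\}<q<p$. Let $u_{x,r}$ be the mean of $u$ on $B_r(x)$, and set
\[
d(x,r)=\Big(\frac1{|B_r|}\int_{B_r(x)}|u-u_{x,r}|^q\Big)^{1/q}\le C\theta(x,r)^{1/p}.
\]
We will use truncations familiar from equations with measure data \cite{BG,KM}. If $G$ is Lipschitz and nondecreasing with $G(0)=0$, then
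\begin{equation}\label{trunc}
\ba(\nabla u)\cdot\nabla\Big(G(|u|)\frac u{|u|}\Big)\ge\min\Big\{G'(|u|),\frac{G(|u|)}{|u|}\Big\}\,e .
\end{equation}

\begin{lemma}\label{lem_cacc}
If $u$ is a solution on $B_r(x)$, $\lambda>0$ and $\lambda\ge d(x,r)$, then
\[
\mu\big(B_{r/2}(x)\cap\{|u-u_{x,r}|\le\lambda\}\big)\le C\lambda\mu(B_r(x))+C\lambda^pr^k .
\]
\end{lemma}
\begin{proof}
Assume $B_r(x)=B_1$ and $u_{0,1}=0$. Let $G'(t)=(1+t/\lambda)^{-q/(p-1)}$, so that $G$ is concave and $G\le C\lambda$. Test \eqref{E} with $\varphi^pG(|u|)u/|u|$, where $\varphi$ is a cutoff equal to $1$ on $B_{1/2}$. By \eqref{trunc} and Young's inequality,
\[
\int\varphi^pG'(|u|)\,d\mu\le C\lambda\mu(B_1)+\frac12\int\varphi^pG'(|u|)\,d\mu+C\lambda^p\int_{B_1}(1+|u|/\lambda)^q .
\]
The last integral is at most $C$.
\end{proof}

\section{Flatness of the energy measure}\label{sec_flat}
This section uses only \eqref{S}.

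\begin{definition}
If $p$ is an integer, let
\[
w(x,r)=\inf_L\ r^{-k-2}\int_{B_r(x)}\dist(\cdot,L)^2\,d\mu ,
\]
where $L$ ranges over affine $k$-planes (points, if $k=0$). If $p$ is not an integer, let $w=\theta$.
\end{definition}
In both cases $w$ is scale invariant, $w\le\theta$, and
\begin{equation}\label{wmon}
w(x,r)\le(R/r)^{k+2}w(x',R)\qquad\text{if }B_r(x)\subset B_R(x').
\end{equation}

\subsection{Energy pinching and flatness}
\begin{lemma}\label{lem_plane}
Let $u$ be a solution and $B\Subset\Omega$ a ball.
\begin{enumerate}
\item[(a)] If $\varphi$ is Lipschitz and vanishes outside $B$, $x_0\in\R^m$ and $|\nu|=1$, then
\[
\Big|\int\varphi\,T\nu\Big|\le C\Lip(\varphi)\int_B|(x-x_0)\cdot\nu|\,d\mu .
\]
\item[(b)] Let $p$ be an integer and $L$ a $k$-plane. If $\Phi\ge0$ is a Lipschitz field of symmetric matrices vanishing outside $B$, then
\[
\int\Phi:T\ge-C\Lip(\Phi)\int_B\dist(\cdot,L)\,d\mu .
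\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take $X=\varphi\,((x-x_0)\cdot\nu)\,\xi$ in \eqref{S}, with $\xi$ constant.

For (b), let $\Pi$ be the projection onto the directions of $L$, and write
\[
T=e\Pi+(T-\Pi T\Pi)-\Pi P\Pi .
\]
The first term contributes a nonnegative amount. Each nonzero entry of the second has an index normal to $L$, so (a) applies to it. Since $L$ has codimension $p$,
\begin{equation}\label{trace}
\tr_{L^\perp}T=\tr_LP .
\end{equation}
Hence $\Phi:\Pi P\Pi\le|\Phi|\tr_{L^\perp}T$, and we apply (a) with $\varphi=|\Phi|$.
\end{proof}

\begin{lemma}\label{lem_pinch}
If $u$ is a solution on $B_{8r}(x)$ and $\mu(B_{8r}(x))\le D\mu(B_r(x))$, then
\[
w(x,r)\,\theta(x,r)\le C(D)\,r^{-k}\int_{B_{2r}(x)}[\vartheta(y,6r)-\vartheta(y,4r)]\,d\mu(y).
\]
\end{lemma}
\begin{proof}
Assume $B_r(x)=B_1$ and $M=\mu(B_1)>0$, and call $W$ the integral on the right. Let $\bar y$ be the barycenter of $\mu|_{B_2}$. Let $\nu_i$ be orthonormal eigenvectors of $\int_{B_2}(y-\bar y)\otimes(y-\bar y)\,d\mu$, with eigenvalues $\lambda_i$. By \eqref{mono},
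\begin{equation}\label{cov}
CW\ge\int_{B_2}\int_{B_2}P(x)(x-y,x-y)\,d\mu(y)\,dx\ge\sum_i\lambda_i\int_{B_2}P(\nu_i,\nu_i).
\end{equation}
Put $\varphi=\min\{1,(2-|x|)_+\}$ and $a_i=\int\varphi P(\nu_i,\nu_i)/\int\varphi\,d\mu\ge0$. By \eqref{cov} and Lemma \ref{lem_plane}(a),
\[
\sum_ia_i=p,\qquad\sum_i\lambda_ia_i\le CW/M,\qquad|1-a_i|\le C\sqrt{D\lambda_i/M}.
\]
Fix $\eta\in(0,1/2)$ such that no integer other than possibly $p$ lies within $m\eta$ of $p$. Let $I=\{i:|1-a_i|\le\eta\}$. For $i\notin I$ we have $\lambda_i\ge cM$, hence $a_i\le CW/M^2$.

If $a_i>\eta$ for some $i\notin I$, then $w\theta\le M^2\le CW$. Otherwise $|p-\#I|\le m\eta$, so $p=\#I$ is an integer. The $k$-plane $\bar y+\operatorname{span}\{\nu_i:i\notin I\}$ then gives $w(0,1)\le\sum_{i\in I}\lambda_i\le CW/M$.
\end{proof}

For non-integer $p$, this is a quantitative form of the mechanism that excludes defect measures in \cite{NVV}.

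\subsection{Summability over scales}
\begin{proposition}\label{prop_sum}
If $u$ is a solution on $B_9$ and $0<\sigma<1$, then
\[
\int_0^1\int_{B_1}w(x,r)\,\theta(x,r)^\sigma\,\frac{dx\,dr}{r^{p+1}}\le C(\sigma)\,\mu(B_9)^{1+\sigma}.
\]
\end{proposition}
\begin{proof}
Let $F=r^{-p}w\theta^\sigma$, and choose $D$ with $8^{m+2}(8^k/D)^\sigma\le1/2$. Call $(x,r)$ doubling if $\mu(B_{8r}(x))\le D\mu(B_r(x))$. If it is not, then $F(x,r)\le\frac12F(x,8r)$ by \eqref{wmon}. We iterate this until we reach a doubling pair or a radius in $[1,8)$. The integral of $F\,dx\,dr/r$ is therefore at most twice its integral over these two kinds of pairs. Radii in $[1,8)$ contribute at most $C\mu(B_9)^{1+\sigma}$.

For a doubling pair with $r<1$ and $y\in B_{2r}(x)$, we have $\vartheta(y,6r)\le C\theta(x,r)$. Also $(a-b)a^{\sigma-1}\le(a^\sigma-b^\sigma)/\sigma$ for $0\le b\le a$. So Lemma \ref{lem_pinch} gives
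\[
F(x,r)\le Cr^{-m}\int_{B_{2r}(x)}[\vartheta(y,6r)^\sigma-\vartheta(y,4r)^\sigma]\,d\mu(y).
\]
We integrate in $x$ and then in $dr/r$. The last integral telescopes, leaving at most $C\int_{B_3}\vartheta(y,6)^\sigma d\mu(y)\le C\mu(B_9)^{1+\sigma}$.
\end{proof}

\section{Approximation by $p$-harmonic functions}\label{sec_approx}
The goal of this section is the following estimate.

\begin{proposition}\label{prop_key}
There are $\kappa,\delta_0>0$ with the following property. Let $u$ be a solution on $B_{100}$, let $0<\delta\le\delta_0$, and suppose that
\begin{equation}\label{flat}
\int_\delta^{50}\int_{B_{50}}w(x,r)\,\frac{dx\,dr}{r^{p+1}}\le\delta .
\end{equation}
Then there is a $p$-harmonic function $v$ on $B_1$ with $\|u-v\|_{L^q(B_1)}\le C\delta^{(1+\kappa)/p}$.
\end{proposition}

\subsection{Balls with small energy}
\begin{lemma}\label{lem_small}
There is $\kappa_1\in(0,1)$ with the following property. Let $u$ be a solution on $B_2$ with $u_{0,2}=0$ and $\mu(B_2)\le\epsilon\le1$, and put $\lambda=\epsilon^{1/(2p)}$. Then there is a $p$-harmonic function $v$ on $B_1$ with $\int_{B_1}|\nabla v|^p\le C\epsilon$ and
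\[
\int_{B_1}|u-v|^p+\int_{B_1\cap\{|u|\le\lambda\}}|\nabla u-\nabla v|^p\le C\epsilon^{1+\kappa_1}.
\]
\end{lemma}
\begin{proof}
Let $Z=B_2\cap\{|u|>\lambda/2\}$ and $H=B_1\cap\{\lambda<|u|<2\lambda\}$. The Sobolev--Poincar\'e inequality with exponent $pm/(m-1)$ gives
\[
|Z|\le C(\epsilon/\lambda^p)^{m/(m-1)},\qquad(\lambda/2)^p|Z|\le\int_Z|u|^p\le C\epsilon|Z|^{1/m}\le C\epsilon^{1+c}.
\]
Test \eqref{E} with $\varphi\,G(|u|)u/|u|$, where $G(t)=\min\{(t-\lambda/2)_+,2\lambda\}$ and $\varphi$ is a cutoff equal to $1$ on $B_1$. By \eqref{trunc},
\[
\mu(H)\le C\lambda\epsilon+C\lambda|Z|^{1/p}\epsilon^{1/p'}\le C\epsilon^{1+c}.
\]
Put $h=\min\{1,(2-|u|/\lambda)_+\}$ and $\tilde u=hu$. Then $|\tilde u|\le\lambda$ and $|\nabla\tilde u|\le C|\nabla u|$. Let $v$ minimize the $p$-energy in $\tilde u+W_0^{1,p}(B_1,\R^n)$. Projecting onto a ball does not increase the energy, so $|v|\le\lambda$.

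Test \eqref{E} with $\zeta=h(\tilde u-v)$. Almost everywhere outside $H$ we have $\ba(\nabla u)\cdot\nabla\zeta=\ba(\nabla\tilde u)\cdot\nabla(\tilde u-v)$. On $H$ both sides are bounded by $C|\nabla u|^{p-1}(|\nabla u|+|\nabla v|)$. Using also the equation for $v$, we get
\[
\int_{B_1}(\ba(\nabla\tilde u)-\ba(\nabla v))\cdot\nabla(\tilde u-v)\le2\lambda\epsilon+C\mu(H)^{1/p'}\epsilon^{1/p}\le C\epsilon^{1+c}.
\]
The integrand is at least $c(|\nabla\tilde u|+|\nabla v|)^{p-2}|\nabla\tilde u-\nabla v|^2$. With H\"older's inequality if $p<2$, this gives $\int_{B_1}|\nabla(\tilde u-v)|^p\le C\epsilon^{1+c}$ for a smaller $c$. We conclude by the Poincar\'e inequality and the bound on $\int_Z|u|^p$.
\end{proof}

\subsection{The sign of the concentrated stress}
The set $\{|u|>\lambda\}$ may carry most of the energy. We show that its stress is almost nonnegative in a weak sense, as that of a $k$-varifold would be. This is a quantitative relative of the rectifiability theorem of Ambrosio and Soner \cite{AS}.

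\begin{lemma}\label{lem_sign}
Let $p$ be an integer. In Lemma \ref{lem_small}, assume moreover that $u$ is a solution on $B_9$, that $\mu(B_9)\le\epsilon$, and that $\epsilon$ is small. Then every Lipschitz matrix field $\Phi\ge0$ vanishing outside $B_{1/2}$ satisfies
\[
\int\Phi:(T_u-T_v)\ge-C\epsilon^{1+c}\Lip(\Phi).
\]
\end{lemma}
\begin{proof}
Assume $\Lip(\Phi)=1$. For $i\ge0$ let $J_i=2^i\lceil\epsilon^{-1/(4p)}\rceil$. By Proposition \ref{prop_sum} with $\sigma=1/(8p)$, there is $t_i\in[2^{-2J_i},2^{-J_i}]$ such that
\begin{equation}\label{goodscale}
t_i^{-p}\int_{B_1}w(x,t_i)\theta(x,t_i)^\sigma dx\le C\epsilon^{1+\sigma}/J_i .
\end{equation}
The sequence $t_i$ is nonincreasing. By Fubini's theorem,
\begin{equation}\label{fub}
t_i^{-p}\int_{B_1}\theta(x,t_i)\,dx\le C\epsilon .
\end{equation}
Define
\[
Y_i=\{x\in B_{1/2}:\theta(x,t_i/4)>J_i^{-4p}\},\qquad Y_i'=\{x\in B_1:\theta(x,t_i)>4^{-k}J_i^{-4p}\}.
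\]
Then $B_{3t_i/4}(Y_i)\subset Y_i'$, and \eqref{fub} gives $\sum_i|Y_i'|\le C\epsilon\sum_i2^{-pJ_i}J_i^{4p}\le C\epsilon$.

Let $x\in B_{1/2}$ be a Lebesgue point of $u$ outside all the $Y_i$. Then $\theta(x,2^{-j})\le J_i^{-4p}$ for $j\ge2J_i+2$, and $\theta(x,2^{-j})\le\epsilon$ for all $j\ge0$. Hence
\begin{equation}\label{point}
|u(x)|\le C\epsilon^{1/p}+C\sum_{j\ge0}\theta(x,2^{-j})^{1/p}\le CJ_0\epsilon^{1/p}+C\sum_iJ_i^{-3}\le C\epsilon^{3/(4p)}\le\lambda .
\end{equation}

Set $\psi_{-1}=0$, $\psi_i=\max_{l\le i}(1-4\dist(\cdot,Y_l)/t_l)_+$ and $\psi=\lim\psi_i$. The function $\phi_i=\psi_i-\psi_{i-1}$ takes values in $[0,1]$, is $8/t_i$-Lipschitz, and vanishes outside $B_{t_i/4}(Y_i)$. Let $K_t$ be a standard even mollifier supported in $B_t$, and write
\[
\phi_i\Phi=\int_{Y_i'}K_{t_i/2}(\cdot-x)\,\phi_i\Phi\,dx .
\]
Apply Lemma \ref{lem_plane}(b) to each integrand, with the best plane for $B_{t_i}(x)$. By the Cauchy--Schwarz inequality, \eqref{goodscale} and \eqref{fub},
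\[
\int\phi_i\Phi:T_u\ge-Ct_i^{-p}\int_{Y_i'}\sqrt{w(x,t_i)\theta(x,t_i)}\,dx\ge-C\big(J_i^{4p\sigma-1}\epsilon\big)^{1/2}\epsilon^{1/2}=-C\epsilon J_i^{-1/4}.
\]
Summing over $i$ gives $\int\psi\Phi:T_u\ge-C\epsilon^{1+c}$. Finally,
\[
T_u-T_v=\psi T_u+(1-\psi)(T_u-T_v)-\psi T_v .
\]
By \eqref{point} and Lemma \ref{lem_small}, the middle term has norm at most $C\epsilon^{1+\kappa_1/p}$ in $L^1(B_{1/2})$. By \eqref{uhl} we have $|T_v|\le C\epsilon$ on $B_{1/2}$, so the last term has norm at most $C\epsilon\sum|Y_i'|\le C\epsilon^2$.
\end{proof}

In order to patch different balls together, we replace $v$ by a mollification of $u$.

\begin{corollary}\label{cor_moll}
Let $p$ be an integer and let $u$ be a solution on $B_9$ with $\mu(B_9)\le\epsilon$, where $\epsilon$ is small. Put $t=\epsilon^{\kappa_1/(p(m+2))}$ and $U=K_t*u$. For $\zeta\in W^{1,p}_0(B_{1/4},\R^n)$, and for Lipschitz $\Phi\ge0$ vanishing outside $B_{1/4}$,
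\[
\Big|\int\ba(\nabla U)\cdot\nabla\zeta\Big|\le C\epsilon^{1/p'+c}\|\nabla\zeta\|_{L^p},\qquad\int\Phi:(T_u-T_U)\ge-C\epsilon^{1+c}\Lip(\Phi).
\]
\end{corollary}
\begin{proof}
On $B_{1/4}$, Lemma \ref{lem_small} and \eqref{uhl} give $|\nabla v|\le C\epsilon^{1/p}$ and
\[
|\nabla U-\nabla v|\le Ct^{-m-1}\|u-v\|_{L^1(B_1)}+Ct^{\alpha_0}\epsilon^{1/p}\le C\epsilon^{1/p+c}.
\]
Now use the equation for $v$ and Lemma \ref{lem_sign}.
\end{proof}

\subsection{Concentration along a plane}
\begin{proof}[Proof of Proposition \ref{prop_key}]
By \eqref{wmon} and \eqref{flat}, $w(0,20)\le C\delta$. If $\mu(B_2)\le\delta^{1-\kappa_1/4}$, the result follows from Lemma \ref{lem_small}, because $(1-\kappa_1/4)(1+\kappa_1)\ge1+\kappa_1/2$. This covers all non-integer $p$.

So let $p\ge2$ be an integer and $\mu(B_2)>\delta^{1-\kappa_1/4}$. The best plane $L$ for $B_{20}$ must then meet $B_3$. We move the origin to a point of $L\cap B_3$, and use coordinates $x=(y,z)\in\R^k\times\R^p$ with $L=\{z=0\}$. If $k=0$, the variable $y$ and all derivatives in $y$ are absent. Put $Q_a=\{|y|<a,\ |z|<a\}$. The original unit ball lies in $Q_4$, and
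\begin{equation}\label{height}
\mu(Q_5)\ge\delta^{1-\kappa_1/4},\qquad\int_{Q_{12}}|z|^2d\mu\le C\delta .
\end{equation}

Let $s=\delta^{\kappa_*}$, where $\kappa_*>0$ is small. We write $O^*(X)$ for a quantity bounded by $Cs^{-C}X$, with an exponent independent of $\kappa_*$. Finitely many errors of the form $O^*(\delta^{c})$ will occur, with $c>0$ independent of $\kappa_*$. We choose $\kappa_*$, and then $\delta_0$, so that all of them are at most $s^2$.

Write $w_y(r)=w((y,0),r)$. Averaging \eqref{wmon} over nearby centers and radii, we get from \eqref{flat}
\begin{equation}\label{flatL}
\int_{|y|<8}w_y(8s)\,dy+\int_{8s}^1\int_{|y|<8}w_y(r)\,dy\,\frac{dr}r\le C\delta .
\end{equation}
Let $e_L=\tr_LP$. Take $X=\varphi^2\,(0,z)$ in \eqref{S}, where $\varphi$ is a product of cutoffs in $y$ and in $z$, equal to $1$ on $Q_{11}$ and supported in $Q_{12}$. The mixed entries of $T$ are bounded by $C\sqrt{e\,e_L}$, and $|\nabla_z\varphi|\le C|z|$. So \eqref{trace} gives $\int\varphi^2e_L\le C\int\varphi|z|\sqrt{e\,e_L}+C\delta$, whence
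\begin{equation}\label{tilt}
\int_{Q_{11}}e_L\le C\delta .
\end{equation}

\paragraph{Step 1: moments of the core.}
Let $\chi$ be a smooth radial cutoff on $\R^p$, equal to $1$ for $|z|\le1$ and supported in $|z|<2$. For $|y|<10$, with $K_s$ now a mollifier on $\R^k$, define
\[
\av F(y)=\int K_s(y-y')\chi(z/s)F(y',z)\,dy'dz,
\]
and set $M_0=\av e$, $M_1=\av{ze}$, $M_2=\av{|z|^2e}$. Indices $i,j$ refer to $y$, and $a,b$ to $z$. Let $f=1$ or $f=z_b$, and let $h$ be any index. Test \eqref{S} with $K_s(y-\cdot)\chi(z/s)f$ times the $h$-th basis vector. Since $\mu(Q_{12}\cap\{|z|\ge s\})=O^*(\delta)$, we obtain
\begin{equation}\label{mom}
\sum_i\partial_i\av{fT_{ih}}=\sum_a\av{\partial_af\,T_{ah}}+O^*(\delta).
\end{equation}
By \eqref{tilt}, $\av{fT_{ij}}=\delta_{ij}\av{fe}+O^*(\delta)$. All these errors are convolutions with $K_s$, so their derivatives are also $O^*(\delta)$. The choices $(f,h)=(1,j)$, $(z_a,j)$ and $(1,a)$ therefore give
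\begin{equation}\label{mom2}
\nabla M_0=O^*(\delta),\qquad\partial_jM_1^a=-\av{P_{aj}}+O^*(\delta),\qquad\Delta M_1=O^*(\delta).
\end{equation}
Thus $M_0=\Theta+O^*(\delta)$, where $\Theta=M_0(0)$. By \eqref{height}, $\Theta\ge c\delta^{1-\kappa_1/4}$, so $\delta/\Theta\le C\delta^{\kappa_1/4}$. Integrating $M_0$ over balls of $\R^k$, we find that $\mu(Q_9)\le C\Theta$ and
\begin{equation}\label{ahl}
c\Theta r^k\le\mu(B_{r/2}(y,0))\le\mu(B_r(y,0))\le C\Theta r^k\qquad(|y|\le8,\ 8s\le r\le1).
\end{equation}
In particular $\int_{Q_9}|z|\,d\mu\le C\sqrt{\Theta\delta}$. Using \eqref{mom} with $(f,h)=(z_b,a)$, we get for $|y|\le8$
\begin{equation}\label{mom3}
M_1=O^*(\sqrt{\Theta\delta}),\qquad\av{P_{ab}}=M_0\delta_{ab}-\av{T_{ab}}=\Theta\delta_{ab}+O^*(\sqrt{\Theta\delta}).
\end{equation}

\paragraph{Step 2: the core is thin.}
We claim that
\begin{equation}\label{thin}
\mu(Q_7\cap\{|z|\ge s\})\le C\delta,\qquad\int_{|y|<8}\Big(M_2-\frac{|M_1|^2}{M_0}\Big)dy\le Cs^2\delta .
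\end{equation}
Let $B=B_r(y,0)$ be as in \eqref{ahl}, and let $L'$ be its best plane. This plane contains the barycenter $(y',z')$ of $\mu|_B$, and $z'=O^*(\sqrt{\delta/\Theta})$. Let $\varphi$ be a standard cutoff for $B$, equal to $1$ on $B_{r/2}(y,0)$. Let $\xi$ and $\nu$ be unit vectors, with $\xi$ parallel to $L$ and $\nu$ normal to $L'$. By Lemma \ref{lem_plane}(a) and \eqref{ahl},
\[
\xi\cdot\nu\int\varphi\,d\mu=\int\varphi\,T(\nu,\xi)+\int\varphi\,P(\nu,\xi)\le Cr^k\Theta^{1/2}\Big(w_y(r)+r^{-k}\int_Be_L\Big)^{1/2}.
\]
So the sine $\beta$ of the largest angle between $L$ and $L'$ satisfies
\begin{equation}\label{angle}
\Theta\beta^2\le Cw_y(r)+Cr^{-k}\int_Be_L=O^*(\delta).
\end{equation}
Moreover $\big||z-z'|-\dist(x,L')\big|\le2r\beta$ on $B$.

It follows that $\dist(x,L')\ge r/32$ on $B\cap\{|z|\ge r/16\}$. Hence
\[
r^{-k}\mu(B\cap\{|z|\ge r/16\})\le Cw_y(r).
\]
Integrate this in $dy\,dr/r$. A point $(y'',z)\in Q_7$ with $s\le|z|\le1/16$ is counted whenever $8|z|\le r\le16|z|$ and $|y-y''|<r/2$. So \eqref{flatL} bounds the measure of these points by $C\delta$. For $|z|\ge1/16$ we use \eqref{height}. This proves the first claim.

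For the second, take $r=8s$. Then
\[
0\le M_2-|M_1|^2/M_0\le\av{|z-z'|^2e}\le Cs^2\big(w_y(8s)+\Theta\beta^2\big).
\]
Integrate in $y$ and use \eqref{angle}, \eqref{flatL} and \eqref{tilt}.

\paragraph{Step 3: a virial inequality for the core.}
Fix a smooth cutoff $\phi(y)$, equal to $1$ for $|y|\le5$ and supported in $|y|<11/2$. Let $\phi_s=K_s*\phi$. By \eqref{thin}, \eqref{mom2} and \eqref{mom3},
\begin{align*}
\frac12\int\Delta\phi\,M_2&=\frac1{2\Theta}\int\Delta\phi\,|M_1|^2+O(s^2\delta)\\
&=\frac1\Theta\int\phi\,(|\nabla M_1|^2+M_1\cdot\Delta M_1)+O(s^2\delta)
=\frac1\Theta\int\phi\sum_{a,j}\av{P_{aj}}^2+O(s^2\delta).
\end{align*}
Here we have absorbed errors $O^*(\delta\sqrt{\delta/\Theta})$. The matrix $\av P$ is nonnegative, so $\sum_{a,j}\av{P_{aj}}^2$ is at most $\av{e_L}$ times the operator norm of the block $(\av{P_{ab}})$. By \eqref{mom3} we conclude that
\begin{equation}\label{core}
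\frac12\int\Delta\phi_s\,\chi(z/s)|z|^2\,d\mu\le\int\phi_s\,\chi(z/s)\,e_L+Cs^2\delta .
\end{equation}

\paragraph{Step 4: the Pohozaev inequality.}
Let $\gamma=\gamma(n,p)\in(0,1/2)$ be a constant to be fixed in Step 5. Define
\begin{gather*}
\omega(r)=\min\Big\{1,\Big(\frac r{20s}-1\Big)_+\Big\}\,\min\{r^{-\gamma},(r/s)^\gamma\},\\
g(r)=\int_r^\infty\omega(t)\frac{dt}t,\qquad\Psi(z)=\int_0^{|z|}tg(t)\,dt .
\end{gather*}
Since $r^\gamma\omega(r)$ is nondecreasing and at most $1$, we have $\omega\le g\le r^{-\gamma}/\gamma$. Hence $\Psi\le C$ for $|z|\le6$. For $|z|\le20s$ we have $\omega=0$ and $\Psi=g(0)|z|^2/2$, with $g(0)\le Cs^{-\gamma}$. Let $\Pi$ be the projection onto the $p-1$ directions of $\R^p$ orthogonal to $z$. Then $\nabla^2_z\Psi=(g-\omega)I+\omega\Pi$.

Let $\varphi=\phi_s(y)\chi_1(z)$, where $\chi_1$ is a radial cutoff, equal to $1$ for $|z|\le5$ and supported in $|z|<6$. Take $X=(-\nabla_y(\varphi\Psi),\nabla_z(\varphi\Psi))$ in \eqref{S}. The mixed terms cancel because $T$ is symmetric. Using \eqref{trace}, \eqref{height} and \eqref{tilt}, we obtain
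\[
\int\varphi(g-\omega)e_L+\int\varphi\omega\,\Pi:T=\int\Delta\phi_s\,\chi_1\Psi\,d\mu+O(\delta).
\]
By \eqref{thin}, we may replace $\chi_1$ by $\chi(z/s)$ on the right at the cost $O(\delta)$. By \eqref{core}, the right side is then at most
\[
g(0)\int\phi_s\chi(z/s)e_L+C\delta\le\int\varphi(g-\omega)e_L+C\delta .
\]
Therefore
\begin{equation}\label{poh}
\int\varphi\omega\,\Pi:T_u\le C\delta .
\end{equation}

\paragraph{Step 5: decay in the neck.}
Let $\mathcal N=Q_6\cap\{|z|>20s\}$. By \eqref{thin}, Corollary \ref{cor_moll} applies to $u(x+s\,\cdot)$ for every $x\in\overline{\mathcal N}$, with the same $\epsilon=Cs^{-k}\delta$. It produces a single mollification $U$ of $u$, at a scale smaller than $s$. Again by \eqref{thin},
\begin{equation}\label{U}
\int_{\mathcal N}|\nabla U|^p\le C\delta,\qquad\int_{\mathcal N}|u-U|^p\le Cs^p\delta .
\end{equation}
Take a partition of unity at scale $s$, which costs only factors $O^*(1)$. Corollary \ref{cor_moll} and \eqref{poh} give
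\begin{equation}\label{Ueq}
\Big|\int\ba(\nabla U)\cdot\nabla\zeta\Big|\le O^*(\delta^{1/p'+c})\|\nabla\zeta\|_{L^p}\qquad\text{for }\zeta\in W_0^{1,p}(\mathcal N,\R^n),
\end{equation}
and $\int\varphi\omega\,\Pi:T_U\le C\delta$.

Write $\nabla'=(\nabla_y,\partial_{|z|})$. Since $p\ge2$,
\[
\Pi:T_U=p|\nabla U|^{p-2}|\nabla'U|^2-|\nabla U|^p\ge p|\nabla'U|^p-|\nabla U|^p .
\]
Let $\mathcal I=\int\varphi\omega|\nabla U|^p$, and let $\bar U$ be the mean of $U$ over the spheres on which $y$ and $|z|$ are constant. By Jensen's inequality,
\[
\int\varphi\omega|\nabla\bar U|^p\le\int\varphi\omega|\nabla'U|^p\le\mathcal I/p+C\delta .
\]
As in Sacks and Uhlenbeck \cite{SU}, we test \eqref{Ueq} with $\zeta=\varphi\omega(U-\bar U)$, for which $\|\nabla\zeta\|_{L^p}=O^*(\delta^{1/p})$. Young's inequality and the Poincar\'e inequality on $S^{p-1}$, with constant $C_P$, give
\[
\mathcal I\le\frac{\mathcal I}{p'}+\frac1p\int\varphi\omega|\nabla\bar U|^p+C_P\int_{\mathcal N}|z||\nabla(\varphi\omega)||\nabla U|^p+C\delta .
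\]
We have $|z||\nabla(\varphi\omega)|\le\gamma\varphi\omega+C$. So by \eqref{U},
\[
\mathcal I\le\Big(1-\frac{p-1}{p^2}+C_P\gamma\Big)\mathcal I+C\delta .
\]
Fix $\gamma$ with $C_P\gamma\le(p-1)/(2p^2)$. Then $\mathcal I\le C\delta$. Put $\rho=\sqrt s$ and $\mathcal A=Q_4\cap\{\rho<|z|<2\rho\}$. On $\mathcal A$ we have $\varphi\omega=|z|^{-\gamma}$, so
\begin{equation}\label{gain}
\int_{\mathcal A}|\nabla U|^p\le C\rho^\gamma\delta .
\end{equation}

\paragraph{Step 6: removing the core.}
Let $\mathcal T=Q_4\cap\{|z|<2\rho\}$, and let $h(y)$ be the mean of $U(y,\cdot)$ on $\rho<|z|<2\rho$. On $Q_4$ define $\hat U=U+\chi(z/\rho)(h-U)$. The Poincar\'e inequality on the annulus and \eqref{gain} give $\int_{\mathcal T}|\nabla\hat U|^p\le C\rho^\gamma\delta$.

Given $\zeta\in W^{1,p}_0(Q_4,\R^n)$, put $\zeta'=(1-\chi(z/\rho))\zeta$. On each $p$-dimensional slice, $W_0^{1,p}$ embeds in $L^l$ for every $l<\infty$. So $\|\nabla\zeta'\|_{L^p}\le C_l\rho^{-p/l}\|\nabla\zeta\|_{L^p}$ by H\"older's inequality. We choose $p/l=\gamma/(2p')$. The functions $\ba(\nabla\hat U)\cdot\nabla\zeta$ and $\ba(\nabla U)\cdot\nabla\zeta'$ agree outside $\mathcal T$, and the second vanishes for $|z|<\rho$. Hence \eqref{Ueq} and \eqref{gain} give
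\[
\Big|\int\ba(\nabla\hat U)\cdot\nabla\zeta\Big|\le C(\rho^{\gamma/2}\delta)^{1/p'}\|\nabla\zeta\|_{L^p}.
\]
Let $v$ be the $p$-harmonic function on $Q_4$ with the boundary values of $\hat U$. Taking $\zeta=\hat U-v$ and using $p\ge2$, we get
\[
\int_{Q_4}|\hat U-v|^p\le C\int_{Q_4}|\nabla(\hat U-v)|^p\le C\rho^{\gamma/2}\delta .
\]

It remains to compare $u$ with $\hat U$. Outside $\mathcal T$ we use \eqref{U}. In $\mathcal T$ we apply Hardy's inequality $\int_{\R^p}|f|^p\le\int_{\R^p}|z|^p|\nabla f|^p$ to $f=\chi(z/\rho)(u-h)$ on each slice. By \eqref{height}, \eqref{U} and \eqref{gain},
\[
\int_{\mathcal T}|u-\hat U|^p\le C\int_{\mathcal T}|z|^pd\mu+C\int_{\mathcal A}\big(|u-U|^p+|U-h|^p\big)\le C\delta .
\]
Since $|\mathcal T|\le C\rho^p$ and $q<p$, H\"older's inequality yields
\[
\|u-v\|_{L^q(Q_4)}\le C\delta^{1/p}\big(s+\rho^{p/q-1}+\rho^{\gamma/(2p)}\big).
\]
Each term in parentheses is a positive power of $\delta$.
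\end{proof}

\section{Regularity estimates}\label{sec_reg}
\subsection{$\epsilon$-regularity theorem}
\begin{proposition}\label{prop_decay}
There are $\epsilon_1,\tau_0\in(0,1)$ such that every solution on $B_{1000}$ with $\mu(B_{1000})\le\epsilon_1$ satisfies $\theta(0,\tau_0)\le\frac12\theta(0,1000)$.
\end{proposition}
\begin{proof}
Let $\epsilon=\mu(B_{1000})>0$. By monotonicity, $\theta(x,r)\le\epsilon$ for $x\in B_{100}$ and $r\le100$. By Proposition \ref{prop_key} and \eqref{uhl}, any solution satisfying \eqref{flat} with $\delta\le\delta_0$ obeys
\begin{equation}\label{osc}
d(0,\tau)\le C_1\tau\,d(0,1)+C\tau^{-m}\delta^{(1+\kappa)/p}\qquad(0<\tau\le1/2).
\end{equation}
Put $p_1=p/(1+\kappa/2)<p$. Fix $a,\sigma\in(0,1/2)$ and then $\tau\in(0,1/2)$ such that
\[
2p^2a+p(p+2)\sigma\le\tfrac12(p-p_1),\qquad C_1\tau\le\tfrac12\tau^{1-a}.
\]
Write $r_j=\tau^j$ and $d_j(x)=d(x,r_j)$. Call an index $j\ge0$ \emph{bad} for $x$ if $d_{j+1}(x)>\tau^{1-a}d_j(x)$.

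Since $\mu=|\nabla u|^pdx$, $\mu$-almost every $x$ is a Lebesgue point at which $u$ is $L^p$-differentiable and $\nabla u(x)\ne0$. At such a point $d_{j+1}(x)/d_j(x)\to\tau$, so only finitely many indices are bad. We consider only these points of $B_1$. Let $G$ be the set of those with no bad index. For dyadic numbers $d$, let $A_{j,d}$ be the set of those whose last bad index is $j$ and for which $d/2<d_{j+1}(x)\le d$. Only values $d\le C\epsilon^{1/p}$ occur.

We will use the following observation twice. Suppose that $\sum_{i\ge l}d_i\le\lambda$ on a set $Y$ of Lebesgue points. Comparing means shows that $|u(x')-u_{x,r_l}|\le C\lambda$ whenever $x,x'\in Y$ and $|x-x'|<r_l/2$. So Lemma \ref{lem_cacc} gives
\begin{equation}\label{clean}
\mu(Y\cap B_{r_l/2}(x))\le C\lambda\mu(B_{r_l}(x))+C\lambda^pr_l^k\qquad(x\in Y).
\end{equation}

\paragraph{Energy of $A_{j,d}$ in one ball.}
Choose $l>j$ so that $t=r_l/r_j$ satisfies $\tau d^{2p}<t\le d^{2p}$. No index after $j$ is bad, so \eqref{clean} applies to $Y=A_{j,d}$ with $\lambda=Ct^{1-a}d$. Let $x\in A_{j,d}$, and sum \eqref{clean} over a maximal $r_l/2$-separated subset of $A_{j,d}\cap B_{r_j}(x)$. This gives
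\begin{equation}\label{oneball}
\mu(A_{j,d}\cap B_{r_j}(x))\le Cr_j^k(\lambda\epsilon+\lambda^pt^{-p})\le Cr_j^kd^{\,p-2p^2a}.
\end{equation}

\paragraph{Number of balls.}
Let $\delta=d^{p_1}$. If $\epsilon_1$ is small, every $x\in A_{j,d}$ satisfies
\begin{equation}\label{notflat}
\int_{\delta r_j}^{50r_j}\int_{B_{50r_j}(x)}w(x',r)\,\frac{dx'\,dr}{r^{p+1}}>\delta r_j^k .
\end{equation}
Otherwise \eqref{osc} would apply to $u(x+r_j\,\cdot)$. Since $j$ is bad, it would give $d\le Cd^{(1+\kappa)/(1+\kappa/2)}$, which is false for small $d$.

The pairs with $\theta(x',r)\le\delta^{p+2}$ contribute at most $C\delta^2r_j^k\le\frac12\delta r_j^k$ to \eqref{notflat}. For the other pairs, $w\le\delta^{-(p+2)\sigma}w\theta^\sigma$. Let $n_j$ be the cardinality of a maximal $r_j$-separated subset of $A_{j,d}$. As $j$ varies and $x$ runs through these subsets, the domains in \eqref{notflat} overlap at most $C\log(1/\delta)$ times. Proposition \ref{prop_sum}, rescaled to $B_{900}$, therefore gives
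\[
\sum_jn_jr_j^k\le C\delta^{-1-(p+2)\sigma}\log(1/\delta)\,\epsilon^{1+\sigma}.
\]
Together with \eqref{oneball}, this yields $\sum_j\mu(A_{j,d})\le Cd^{(p-p_1)/2}\log(1/d)\,\epsilon^{1+\sigma}$. Summing over $d$, we obtain $\mu(B_1\setminus G)\le C\epsilon^{1+\sigma}$.

\paragraph{Conclusion.}
For every $l\geq 0$, \eqref{clean} applies to $Y=G$ with $\lambda=Cr_l^{1-a}\epsilon^{1/p}$. We use it at a point of $G\cap B_{r_l/4}$, if there is one, and get
\[
\theta(0,r_l/4)\le C\big(r_l^{p(1-a)}+\epsilon^{1/p}+r_l^{-k}\epsilon^\sigma\big)\,\epsilon .
\]
Since $\epsilon=1000^k\theta(0,1000)$, it suffices to choose $l$ large and then $\epsilon_1$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_eps}]
Assume $B_{2r}(x)=B_2$ and let $\theta_0=\theta(0,2)\le\epsilon_0$. Iterating Proposition \ref{prop_decay}, we find $\beta>0$ with $\theta(y,r)\le Cr^{p\beta}\theta_0$ for $y\in B_{7/4}$ and $r\le1/4$. By Morrey's lemma, $[u]_{C^{0,\beta}(B_{3/2})}\le C$.

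The passage to $C^{1,\alpha}$ is standard (compare \cite{HL}), and we recall it. Let $v$ be the $p$-harmonic function with the boundary values of $u$ on $B_r(y)\subset B_{3/2}$. Then $|u-v|\le Cr^\beta$. Put $V(\xi)=|\xi|^{(p-2)/2}\xi$. Testing \eqref{E} with $u-v$ gives $\int_{B_r(y)}|V(\nabla u)-V(\nabla v)|^2\le Cr^\beta\mu(B_r(y))$. With \eqref{uhl}, for $t\le r/2$ and some $\alpha_1>0$,
\begin{gather*}
\mu(B_t(y))\le C\big((t/r)^m+r^\beta\big)\mu(B_r(y)),\\
\inf_\xi\int_{B_t(y)}|V(\nabla u)-\xi|^2\le C\big((t/r)^{m+\alpha_1}+r^\beta\big)\mu(B_r(y)).
\end{gather*}
Iterating the first inequality gives $\mu(B_r(y))\le C_\eta r^{m-\eta}\theta_0$ for $y\in B_{5/4}$ and every $\eta>0$. In the second we take $t=r^{1+\beta/(m+\alpha_1)}$ and $\eta$ small, which bounds its right side by $Ct^{m+c}\theta_0$. By Campanato's theorem, $V(\nabla u)$ has H\"older norm at most $C\theta_0^{1/2}$ on $B_1$. This proves the estimate, after decreasing $\epsilon_0$.
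\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_partial}]
If $u$ is continuous at $x$, then $\theta(x,r)\to0$ by Lemma \ref{lem_cacc}. So by Theorem \ref{th_eps}, $\cS(u)$ equals $\{x:\lim_{r\to0}\theta(x,r)>0\}$, and its complement is an open set on which $u$ is locally $C^{1,\alpha}$. This set is $\cH^k$-null by \cite[Section 2.4.3]{EG}, and it is empty if $k=0$. Finally $\theta(x,2r)>\epsilon_0$ on $\cB_r(u)$. Hence an $r$-separated subset of $\cB_r(u)$ has at most $C\Lambda r^{-k}$ points.
\end{proof}

\subsection{Cone-splitting}
The rest of the paper proves Theorem \ref{th_mink}. The scheme is that of \cite{NV1}, which was adapted to $p$-minimizers in \cite{Ve}. We phrase it in terms of $P$, so that no strong convergence is needed for non-integer $p$.

Let $\ell=m-\lfloor p\rfloor-1$ for the first statement of the theorem, and $\ell=m-b-2$ for the second. Constants may now depend on $N$ and $\Lambda$. After covering, rescaling and enlarging $\Lambda$, we may assume that $u$ is defined on $B_{100}$ and that $\theta(x,t)\le\Lambda$ for $x\in B_{50}$ and $t\le50$. Put
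\[
S_r=\{x\in B_1:\theta(x,r)\ge\epsilon_0\},\qquad\text{so that}\quad\cB_r(u)\subset S_{2r}.
\]

\begin{lemma}\label{lem_nd}
There is $\eta>0$ such that, if $t\le2$ and $x\in S_{\eta t}$, then $t^{-k}\int_{B_t(x)}\tr_VP\ge\eta$ for every subspace $V$ of dimension $\ell+1$.
\end{lemma}
\begin{proof}
Otherwise, after rescaling and rotating, there are stationary maps $u_i:B_2\to N$ of bounded energy with $\theta_{u_i}(0,1/i)\ge\epsilon_0$ and $\int_{B_1}\tr_VP_i\to0$. A subsequential limit $\mu_\infty$ of their energy measures satisfies $\mu_\infty(\overline B_t)\ge\epsilon_0t^k$ for all $t<1$.

For $\xi\in V$ and $\varphi\in C_c^\infty(B_1)$, \eqref{S} gives $\int\partial_\xi\varphi\,d\mu_i=\int P_i(\nabla\varphi,\xi)\to0$. So $\mu_\infty$ is invariant along $V$ in $B_1$, and $\mu_\infty(\overline B_t)\le Ct^{\ell+1}$. For the first statement of the theorem we have $\ell+1>k$, a contradiction.

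Under \eqref{B} we use two results of \cite[Sections 3.2--3.5]{NVV}. Stationary maps of bounded energy subconverge strongly in $W^{1,p}_{\rm loc}$ to a stationary map, and every stationary map has $\dim\cS\le m-b-2$. They are stated there for homogeneous $N$. As pointed out in \cite[Section 1.3.2]{NVV}, homogeneity enters only through the $\epsilon$-regularity theorem, so by Theorem \ref{th_eps} they hold for every $N$. The limit of the $u_i$ is invariant along $V$ in $B_1$ and has positive density at $0$. Its singular set thus contains $V\cap B_1$, which has dimension $m-b-1$. This is again a contradiction.
\end{proof}

We call a set \emph{$t$-thin} if it lies in the $t$-neighborhood of an affine $(\ell-1)$-plane. For $\ell=0$ this means that it is empty.

\begin{lemma}\label{lem_span}
Given $\rho,\eta_2\in(0,1)$, there is $\eta_1\in(0,\eta/3)$ with the following property. Let $t\le1$, $x\in S_{\eta_1t}$ and $E\in\R$. If the set
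\[
\{y\in B_t(x):\ E-\eta_1<\vartheta(y,\rho t)\le\vartheta(y,6t)\le E\}
\]
is not $\rho t$-thin, then $\vartheta(x,\rho t)\ge E-\eta_2$.
\end{lemma}
\begin{proof}
Rescale $B_t(x)$ to $B_1$. Choose $y_0,\dots,y_\ell$ in the set, each at distance at least $\rho$ from the affine span of the previous ones. Let $L$ be their affine span, and let $y$ be the point of $L$ nearest to $0$. By \eqref{mono}, $\int_{B_2}P(x-y_i,x-y_i)\,dx\le C\eta_1$. Taking linear combinations,
\[
\int_{B_2}\big(\tr_LP+P(x-y,x-y)\big)\,dx\le C_\rho\eta_1 .
\]
We have $P(y,y)\le2P(x-y,x-y)+2p|x|^2e$. If $y\ne0$, apply Lemma \ref{lem_nd} at scale $t'=\eta_1^{1/(k+2)}$, with $V$ spanned by $y$ and the directions of $L$. For small $\eta_1$ this is allowed, and it gives
\[
\eta|y|^2\le C_\rho\eta_1(t')^{-k}+C(t')^2\le C_\rho(t')^2 .
\]
The function $\vartheta(\cdot,\rho)$ is $C_\rho$-Lipschitz on $B_1$. By \eqref{S}, its derivatives along $L$ are at most $C_\rho\int_{B_2}\sqrt{e\tr_LP}\le C_\rho\sqrt{\eta_1}$. Moving from $y_0$ to $y$ and then to $0$, we get $\vartheta(0,\rho)\ge E-C_\rho t'$.
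\end{proof}

\subsection{Volume estimates on the singular set}
For a finite measure $\nu$ let
\[
\beta_\nu(x,t)^2=\inf_L\ t^{-\ell-2}\int_{B_t(x)}\dist(\cdot,L)^2d\nu,
\]
where $L$ ranges over affine $\ell$-planes. If $t\le2$ and $x\in S_{\eta t}$, then
\begin{equation}\label{beta}
\beta_\nu(x,t)^2\le Ct^{-\ell}\int_{B_t(x)}[\vartheta(y,3t)-\vartheta(y,2t)]\,d\nu(y).
\end{equation}
Indeed, rescale to $B_1$, and let $\lambda_1\ge\dots\ge\lambda_m$ be the eigenvalues of the covariance matrix of $\nu|_{B_1}$. Let $V$ be spanned by the first $\ell+1$ eigenvectors. As in \eqref{cov}, the integral in \eqref{beta} is at least $c\lambda_{\ell+1}\int_{B_1}\tr_VP\ge c\eta\lambda_{\ell+1}$. On the other hand $\beta_\nu^2\le m\lambda_{\ell+1}$.

We use the discrete Reifenberg theorem of \cite{NV1} in the form given by Mi\'skiewicz \cite[Theorem 1.1]{Mi}. Let $1\le\ell<m$, let $B_{a_x}(x)\subset B_2$ be disjoint balls, and let $\nu=\sum a_x^\ell\delta_x$. Suppose that
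\[
\int_{B}\int_0^t\beta_\nu(y,\tau)^2\,\frac{d\tau}\tau\,d\nu(y)\le Jt^\ell
\]
for every ball $B\subset B_2$, where $t$ is the radius of $B$. Then $\nu(B_1)\le C(m)\max\{1,J^{1/2}\}$.

\begin{lemma}\label{lem_pack}
There are $\eta_2\in(0,1)$ and $C_0$ with the following property. Let $R\le1$. Consider finitely many disjoint balls $B_{a_x}(x)$, with centers in a ball of radius $R$, such that
\[
a_x\le R,\qquad x\in S_{\eta a_x},\qquad\vartheta(x,6R)-\vartheta(x,a_x)\le\eta_2 .
\]
Then $\sum a_x^\ell\le C_0R^\ell$.
\end{lemma}
\begin{proof}
If $\ell=0$, two distinct centers $x,x'$ would contradict \eqref{beta}, applied to $\delta_x+\delta_{x'}$ with $t$ slightly larger than $|x-x'|$.

Let $\ell\ge1$. Put $\nu_t=\sum_{a_x\le t}a_x^\ell\delta_x$, and let $M<\infty$ be the supremum of $t^{-\ell}\nu_t(B_t(x_0))$ over all $x_0$ and all $t\le R$. By covering, $\nu_t(B_{2t}(x_0))\le CMt^\ell$ for $t\le2R$.

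Fix $x_0$ and $t_0\le R$, and let $\nu$ be the restriction of $\nu_{t_0}$ to $B_{t_0}(x_0)$. For an atom $y$ of $\nu$, $\beta_\nu(y,\tau)$ vanishes unless $B_\tau(y)$ contains a second atom. In that case all atoms in $B_\tau(y)$ have radius less than $\tau$. So for any ball $B$ of radius $t\le2t_0$, \eqref{beta} and Fubini's theorem give
\[
\int_B\int_0^t\beta_\nu^2\,\frac{d\tau}\tau\,d\nu\le CM\int_{2B}\int_{a_y}^t[\vartheta(y,3\tau)-\vartheta(y,2\tau)]\,\frac{d\tau}\tau\,d\nu_t(y)\le CM^2\eta_2t^\ell .
\]
The Reifenberg theorem, rescaled to $B_{2t_0}(x_0)$, yields $M\le C\max\{1,M\sqrt{\eta_2}\}$. Hence $M\le C$ if $\eta_2$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_mink}]
Take $\eta_2$ from Lemma \ref{lem_pack}. Let $\rho\le1/6$ be fixed below, and take $\eta_1$ from Lemma \ref{lem_span}. Let $r\le1$ and let $S$ be an $r$-separated subset of $S_{\eta_1r}$. For the volume estimate it suffices to show that $\#S\le Cr^{-\ell}$. Define
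\[
n(E)=\sup\ (r/R)^\ell\,\#\{y\in S\cap B_R(x_0):\ \vartheta(y,6R)\le E\},
\]
where the supremum is over all $x_0$ and all $R\in[\rho r/6,1]$. This number is finite, and it vanishes for $E<0$. Radii $R\le r$ contribute at most $C_\rho$.

Fix $x_0$ and $R\ge r$, and let $Y$ be the set being counted. For $x\in Y$ put
\[
F(x,t)=\{y\in Y\cap B_t(x):\ \vartheta(y,\rho t)>E-\eta_1\}.
\]
Let $t_x$ be the largest $t\in\{R,R/2,R/4,\dots\}$ such that $t<2r$ or $F(x,t)$ is $\rho t$-thin. Then $t_x\ge r$. If $t_x<R$, Lemma \ref{lem_span} at scale $2t_x$ gives $\vartheta(x,t_x/3)\ge E-\eta_2$.

By Vitali's lemma there is $Y'\subset Y$ such that the balls $B_{t_x/3}(x)$, $x\in Y'$, are disjoint and the balls $B_{t_x}(x)$ cover $Y$. At most $C(m)$ of them have $t_x=R$. So Lemma \ref{lem_pack} gives $\sum_{Y'}t_x^\ell\le CR^\ell$, with $C$ independent of $\rho$.

Let $x\in Y'$. If $t_x<2r$, then $B_{t_x}(x)$ contains at most $C$ points of $S$. Otherwise $F(x,t_x)$ is covered by $C\rho^{1-\ell}$ balls of radius $\rho t_x$, so it has at most $C\rho\,n(E)(t_x/r)^\ell$ points. The rest of $Y\cap B_{t_x}(x)$ is covered by $C\rho^{-m}$ balls of radius $\rho t_x/6$, so it has at most $C_\rho n(E-\eta_1)(t_x/r)^\ell$ points. Summing over $Y'$ gives
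\[
n(E)\le C\rho\,n(E)+C_\rho\big(n(E-\eta_1)+1\big).
\]
Fix $\rho$ with $C\rho\le1/2$. After at most $\Lambda/\eta_1+1$ iterations we get $n(\Lambda)\le C$, that is, $\#S\le Cr^{-\ell}$. Hence $\Vol(B_r(\cB_r(u)))\le Cr^{m-\ell}$. The weak $L^{m-\ell}$ bound follows, since $B_1\cap\{|\nabla u|>1/r\}\subset\cB_r(u)$.

Finally, let $\nu$ be the restriction of $\cH^\ell$ to $\cS(u)\cap B_1$. The volume estimate, applied at all locations and scales, gives $\nu(B_t(x))\le Ct^\ell$. If $\ell=0$, the set is therefore finite. If $\ell\ge1$, \eqref{beta} and Fubini's theorem give
\[
\int\int_0^1\beta_\nu(x,t)^2\,\frac{dt}t\,d\nu(x)\le C\Lambda\,\nu(\R^m)<\infty .
\]
By the theorem of Azzam and Tolsa \cite{AT}, a set of finite $\cH^\ell$ measure on which the inner integral is finite almost everywhere is $\ell$-rectifiable. Applying this to a countable family of balls covering the domain completes the proof.
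\end{proof}

\end{document}
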